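\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ein}{E_{\rm in}}
\newcommand{\Eout}{E_{\rm out}}
\newcommand{\Iout}{I_{\rm out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Growth of Sobolev norms for the harmonic oscillator]{Arnold diffusion and growth of Sobolev norms for the one-dimensional nonlinear harmonic oscillator}
\author{Claude}
\date{Autonomous unpublished manuscript}

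\begin{document}

\begin{abstract}
We prove that the cubic Schr\"odinger equation on the line with harmonic potential, without forcing or external parameters, has smooth solutions whose Sobolev norm of order $s$ increases by an arbitrarily large factor, for every $s>0$, $s\neq1$. For $s\ge3$ the norm goes from an arbitrarily small value to an arbitrarily large one. Thus the trap destroys the a priori bounds of the integrable cubic equation. We show that distant wave packets move in phase space like point vortices, and we construct Arnold diffusion for five vortices of the same sign. As applications we obtain large growth in almost every harmonic trap in any dimension, and unbounded solutions in the plane when one direction is trapped.
\end{abstract}

\maketitle

\section{Introduction}

Let $H=-\partial_x^2+x^2$ be the harmonic oscillator on $L^2(\R)$ and $(h_n)_{n\ge0}$ the Hermite functions, so that $Hh_n=(2n+1)h_n$. For $s\ge0$ we set $\cH^s=D(H^{s/2})$ and $\|u\|_s=\|H^{s/2}u\|_{L^2}$. We study the Gross--Pitaevskii equation
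\begin{equation}\label{GP}
i\partial_tu=-\partial_x^2u+x^2u+\kappa|u|^2u,\qquad (t,x)\in\R\times\R,\quad \kappa=\pm1 .
\end{equation}
Schwartz data give global Schwartz solutions. For small data, conservation of mass and energy keeps $\|u(t)\|_0$ and $\|u(t)\|_1$ comparable with their initial values. We ask whether this holds for any other exponent.

B.~Gr\'ebert and L.~Thomann \cite{GT} proved that \eqref{GP} has many linearly stable quasi-periodic solutions once a small typical potential $V(x)$ is added. With a Hermite multiplier as parameter, KAM tori exist in higher dimensions \cite{LQS}, and small solutions stay small for very long times \cite{GIP}. The physical case $V=0$ is left open in \cite{GT}, where the question of Sobolev growth is also raised for linear equations. Growth has been obtained for time-dependent perturbations of the oscillator, both linear \cite{De,FR,Ma} and nonlinear \cite{Cha}. For the autonomous equation in the plane, \cite{PTV} gives upper bounds and asks for lower ones.

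On $\mathbb T^2$, arbitrarily large growth was proved by J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao \cite{CKSTT} (see also \cite{GK}). Unbounded solutions exist on $\R\times\mathbb T^2$ \cite{HPTV} and, by recent work of X.~Chen, on $\mathbb T^2$ \cite{Che}. Dimension one is different. The rectangles of frequencies used in \cite{CKSTT} are all degenerate. Moreover, without the potential the cubic equation is integrable, and every $H^s$ norm with $s>-1/2$ is controlled by the initial datum for all times \cite{KT,KVZ}. How much of this rigidity survives in a harmonic trap is a question of physical interest \cite{KWW,BPPM}.

Our main result shows that only the bounds given by mass and energy survive.

\begin{theo}\label{main}
Let $\kappa=\pm1$, $s>0$, $s\ne1$ and $K>1$. There is $\delta_0\in(0,+\infty]$ such that, for every $0<\delta<\delta_0$, equation \eqref{GP} has a Schwartz solution satisfying
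\[
\|u(0)\|_s=\delta,\qquad \|u(T)\|_s\ge K\delta\quad\text{for some } T>0 .
\]
If $s\ge3$, then $\delta_0=+\infty$.
\end{theo}

In particular, for $s\ne0,1$ no conserved quantity is comparable with $\|u\|_s^2$ near the origin. For $s\geq3$ we get the exact analogue of the theorem of \cite{CKSTT}. We know of no earlier growth result for \eqref{GP}.

We give two applications. The first concerns traps in any dimension, and its hypothesis holds for almost every choice of frequencies.

\begin{theo}\label{aniso}
Let $d\ge2$, and let $\omega_1,\dots,\omega_d>0$ be such that $\omega_1$ is not a rational linear combination of $\omega_2,\dots,\omega_d$. Let $H_\omega=-\Delta+\sum\omega_j^2x_j^2$. For $s>0$, $s\ne1$, $K>1$ and all small $\delta>0$, the equation $i\partial_tu=H_\omega u+\kappa|u|^2u$ has a Schwartz solution on some interval $[0,T]$ with $\|H_\omega^{s/2}u(0)\|_{L^2}=\delta$ and $\|H_\omega^{s/2}u(T)\|_{L^2}\ge K\delta$.
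\end{theo}

The second one gives infinite growth. It relies on the modified wave operators of Z.~Hani and L.~Thomann \cite{HT}. On $\R^2_{x,y}$ let $X^N$ be the domain of $(1-\Delta+y^2)^{N/2}$.

\begin{theo}\label{partial}
For every sufficiently large integer $N$, the equation
\begin{equation}\label{GP2}
i\partial_tU=-\Delta U+y^2U+\kappa|U|^2U,\qquad (x,y)\in\R^2,
\end{equation}
has a solution $U\in C([0,\infty);X^N)$ with $\limsup_{t\to+\infty}\|U(t)\|_{X^N}=+\infty$.
\end{theo}

\begin{rema}
We do not construct a single solution of \eqref{GP} itself with unbounded norm. For $s<3$ we only obtain a large ratio between the final and initial norms. The proof uses Poincar\'e recurrence, so it gives no bound on $T$ in terms of $K$.
\end{rema}

\section{Statement of the two main steps}

\subsection{The resonant equation and point vortices}
Small solutions of \eqref{GP} are governed by the resonant nonlinearity
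\[
\cR(v)=\frac1\pi\int_0^\pi e^{itH}\big(|e^{-itH}v|^2e^{-itH}v\big)\,dt,
\]
studied by J.~Fennell \cite{Fe} (see \cite{GHT} for its planar analogue). We identify the phase space with $\C$ through $z=x+i\xi$, and denote by $a^w$ the Weyl quantization of a symbol $a$. Set
\[
F(z)=\sqrt{\frac2\pi}\int_0^1e^{-\alpha^2|z|^2/2}\,d\alpha,\qquad
V_v(z)=\la F(z-\cdot)^wv,v\ra .
\]
By the Calder\'on--Vaillancourt theorem, $V_v$ is a real symbol and each of its derivatives is bounded by $C\|v\|_{L^2}^2$. The resonant equation turns out to be a Hartree equation in phase space.

\begin{lemm}\label{hartree}
For $v\in L^2(\R)$ we have $\cR(v)=\frac2\pi V_v^wv$.
\end{lemm}

The operator $V_v^w$ is self-adjoint, and bounded on each $\cH^s$ by $C_s\|v\|_{L^2}^2$. Hence the resonant equation is globally well posed in every $\cH^s$.

At infinity $F(z)-|z|^{-1}$ is exponentially small. This suggests that distant packets of masses $\mu_j$ follow the system
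\begin{equation}\label{PV}
\dot z_j=\sum_{l\ne j}\mu_l\,k(z_j-z_l),\qquad k(z)=\frac{iz}{|z|^3},
\end{equation}
which is the point vortex model of the surface quasi-geostrophic equation. It has the Hamiltonian form $\mu_j\dot z_j=-2i\partial_{\bar z_j}E$, with $E=\sum_{j<l}\mu_j\mu_l/|z_j-z_l|$. The quantities $E$, $\sum\mu_jz_j$ and $\sum\mu_j|z_j|^2$ are conserved. For positive masses there are no collisions and solutions are global.

Let $\varphi_z(y)=\pi^{-1/4}e^{i\xi y-(y-x)^2/2}$ be the coherent state at $z$, and $\cB v(z)=(2\pi)^{-1/2}\la v,\varphi_z\ra$. The map $\cB$ is an isometry into $L^2(\C)$, and
\begin{equation}\label{normB}
\|v\|_s^2\asymp\int_\C\la z\ra^{2s}|\cB v(z)|^2\,dz .
\end{equation}

\begin{theo}\label{vortex}
Let $(z_j)$ be a solution of \eqref{PV} on $[0,\tau_0]$ with positive masses, and let $C_0>0$. For $D\geq1$ set $Z_j(t)=Dz_j(t/D^3)$. Let $v:[0,\tau_0D^3]\to L^2$ be a Lipschitz function such that
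\[
v(0)=\sum_j\sqrt{\mu_j}\,\varphi_{Z_j(0)},\qquad
\|i\dot v-V_v^wv\|_{L^2}\le C_0D^{-6}\quad\text{a.e.}
\]
If $D$ is large enough, then $v=v_*+\sum_jv_j$, where for all $t\in[0,\tau_0D^3]$
\[
\|v_*\|_{L^2}\le CD^{-3},\qquad \|v_j\|_{L^2}^2=\mu_j,\qquad
\int_\C\min(|z-Z_j(t)|,D)^2|\cB v_j|^2\,dz\le C .
\]
The constant $C$ does not depend on $D$.
\end{theo}

\subsection{Diffusion of five vortices}
Theorem \ref{vortex} and \eqref{normB} reduce the problem to the following finite-dimensional statement.

\begin{theo}\label{diffusion}
Let $s>0$, $s\ne1$ and $K>1$. There exist five positive masses and a solution of \eqref{PV} such that, for some $\tau_0>0$,
\[
\sum_{j=1}^5\mu_j|z_j(\tau_0)|^{2s}\ge K\sum_{j=1}^5\mu_j|z_j(0)|^{2s}.
\]
\end{theo}

\subsection{General strategy}
The time $D^3$ in Theorem \ref{vortex} is much longer than the time scale of the dynamics inside a packet. We do not follow this dynamics. We only show that a packet spreads at most like $t^{1/4}$, so that its size remains $O(D^{3/4})$. This is the method of Marchioro and Pulvirenti \cite{MP} for concentrated vorticity. Confinement bounds of order $t^{1/4}$ are known for planar Euler flows \cite{ISG} and for the lowest Landau level equation \cite{ST}.

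For Theorem \ref{diffusion} we use Arnold's mechanism \cite{Ar}. Three vortices form a tight cluster near an unstable collinear configuration, and two light satellites turn around it. From time to time the cluster runs along a homoclinic loop. Each excursion moves a little of the moment of inertia from one satellite to the other, in a direction selected by the timing. The excursions are joined by the recurrence argument of Gidea, de la Llave and Seara \cite{GLS}. We need one Melnikov integral to be nonzero. We prove this by continuing it analytically to a negative mass, where it is controlled by an area.

\subsection*{Plan of the proof}
Section 3 proves Lemma \ref{hartree} and Theorem \ref{vortex}. Section 4 constructs the homoclinic loop and Section 5 proves Theorem \ref{diffusion}. Theorem \ref{main} is proved in Section 6, and Theorems \ref{aniso} and \ref{partial} in Section 7.

\subsection*{Notations}
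We write $\la z\ra=(1+|z|^2)^{1/2}$, and $z\cdot z'=\re(\bar zz')$ for the Euclidean product on $\C$. The notation $A\asymp B$ means $cB\le A\le CB$. Constants are independent of the large parameters $D$ and $R$.

\section{The point vortex limit}

\subsection{The Hartree form}

\begin{proof}[Proof of Lemma \ref{hartree}]
We work in the relative coordinate, as for Haldane's pseudopotentials \cite{Hal}. By density let $v,g$ be Schwartz functions. In the variables $X=(x_1+x_2)/\sqrt2$, $Y=(x_1-x_2)/\sqrt2$ we have $H_{x_1}+H_{x_2}=H_X+H_Y$. Write $v\otimes v=\sum\Phi_n(X)h_n(Y)$ and $g\otimes v=\sum\Psi_n(X)h_n(Y)$. Restricting to $Y=0$ and averaging in time gives
\[
\la\cR(v),g\ra=\frac1{\sqrt2}\sum_nh_n(0)^2\la\Phi_n,\Psi_n\ra .
\]
Since $v\otimes v$ is even in $Y$, only even $n$ contribute. For these,
\[
h_n(0)^2=\frac1{\sqrt\pi}\binom n{n/2}2^{-n}=\frac{2}{\pi\sqrt\pi}\int_0^{\pi/2}\cos^n\theta\,d\theta .
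\]
We may use the last expression for all $n$. By Mehler's formula, the operator $h_n\mapsto r^nh_n$ has Weyl symbol $\frac2{1+r}\exp(-\frac{1-r}{1+r}|z|^2)$. Take $r=\cos\theta$ and substitute $\alpha=\tan(\theta/2)$. The phase space variable associated with $Y$ is $(z_1-z_2)/\sqrt2$, so
\[
\la\cR(v),g\ra=\frac2\pi\big\la F(z_1-z_2)^w(v\otimes v),g\otimes v\big\ra=\frac2\pi\la V_v^wv,g\ra .\qedhere
\]
\end{proof}

\subsection{Symbolic calculus}
A weight is a positive function $m$ with $m(z)\le C\la z-z'\ra^Cm(z')$. The class $S(m)$ consists of the symbols all of whose derivatives are $O(m)$. All the weights below satisfy this definition uniformly in $D$ and $t$. We use three standard facts, in one or two space variables (see \cite[Chapters 4 and 13]{Zw}).

If $a\in S(m_1m_2)$, then
\begin{equation}\label{CV}
|\la a^wf,g\ra|\le C\|m_1\cB f\|_{L^2}\|m_2\cB g\|_{L^2}.
\end{equation}
Indeed $|\la a^w\varphi_z,\varphi_{z'}\ra|\le C_p(m_1m_2)(z)\la z-z'\ra^{-p}$ for every $p$, and Schur's test applies. Next, if the third derivatives of $a$ and $b$ belong to $S(m_1)$ and $S(m_2)$ respectively, then
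\begin{equation}\label{Moyal}
i[a^w,b^w]=\{a,b\}^w+r^w,\qquad r\in S(m_1m_2).
\end{equation}
Finally $\int a|\cB f|^2=\la(a*\gamma)^wf,f\ra$, where $\gamma(z)=\pi^{-1}e^{-|z|^2}$.

The velocity field of $F$ is $\tilde k=-i\nabla F=ig(z)z$, where $g$ is real and $|\partial^\alpha g|\le C_\alpha\la z\ra^{-3-|\alpha|}$. The difference $\tilde k-k$ is exponentially small at infinity.

\subsection{Estimates on the moments}
We place ourselves in the setting of Theorem \ref{vortex}. Define $v_j$ by the linear equation
\[
i\dot v_j=V_{v(t)}^wv_j,\qquad v_j(0)=\sqrt{\mu_j}\,\varphi_{Z_j(0)},
\]
and set $v_*=v-\sum v_j$. This linear flow is unitary, so $\|v_j\|_{L^2}^2=\mu_j$ and $\|v_*\|_{L^2}\le CD^{-3}$.

Choose $L=cD$ with $|Z_j-Z_l|\ge10L$ for $j\neq l$, and let $\rho(z)=\min(\la z\ra,L)$. Let $\psi\asymp\rho$ be a smooth radial function, equal to $\la z\ra$ for $|z|\le L/2$, constant for $|z|\ge L$, with $|\partial^\alpha\psi|\le C_\alpha\rho^{1-|\alpha|}$. Write $\rho_j=\rho(\cdot-Z_j)$ and $\psi_j=\psi(\cdot-Z_j)$. We fix $N=28$ and set
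\[
M_n=\sum_j\int\rho_j^n|\cB v_j|^2,\qquad \delta_D=L^{-N}M_N .
\]
For $n\in\{2,N\}$ we have $\psi^n-\psi^n*\gamma\in S(\rho^{n-2})$. Hence, by \eqref{CV}, for a large constant $C_1$,
\[
Y_n:=C_1+\sum_j\la(\psi_j^n)^wv_j,v_j\ra\asymp M_n .
\]

\begin{lemm}\label{moments}
We have
\[
|\dot Y_2|\le C(D^{-3}+\delta_D^{1/2})M_2,\qquad
|\dot Y_N|\le C(D^{-3}+\delta_D^{1/2})M_N+CM_{N-4}M_2 .
\]
\end{lemm}

\begin{proof}
Fix $j$ and $n\in\{2,N\}$. Let $b(z_1,z_2)$ be the symbol of $i[F(z_1-z_2)^w,\psi_j^n(z_1)^w]$. Then
\begin{equation}\label{deriv}
\frac d{dt}\la(\psi_j^n)^wv_j,v_j\ra=\la b^w(v_j\otimes v),v_j\otimes v\ra-\la(\dot Z_j\cdot\nabla\psi_j^n)^wv_j,v_j\ra .
\end{equation}
By \eqref{Moyal}, $b=\tilde k(z_1-z_2)\cdot\nabla\psi_j^n(z_1)+r$, with
\begin{equation}\label{rem}
r\in S\Big(\rho_j(z_1)^{n-3}\,\big\la(|z_1-Z_j|-L)_+\big\ra^{-4}\la z_1-z_2\ra^{-4}\Big).
\end{equation}
In particular $b\in S(\rho_j(z_1)^n)$. We expand both copies of $v$ in \eqref{deriv}. By \eqref{CV}, the terms containing $v_*$ are $O(D^{-3}M_n)$. There remain the terms $\la b^w(v_j\otimes v_l),v_j\otimes v_{l'}\ra$.

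\smallskip
$\bullet$ \emph{The case $l\ne l'$.} Let $\chi(z_2)$ be a cutoff at scale $L$, equal to $1$ for $|z_2-Z_l|\le L$ and to $0$ for $|z_2-Z_l|\ge2L$. Then $\rho_l=L$ on the support of $1-\chi$, and $\rho_{l'}=L$ on the support of $\chi$. Apply \eqref{CV} to $(1-\chi)b$ with
\[
m_1=\rho_j(z_1)^{n/2}(\rho_l(z_2)/L)^{N/2},\qquad m_2=\rho_j(z_1)^{n/2},
\]
and symmetrically to $\chi b$. This gives $O(\delta_D^{1/2}M_n)$.

\smallskip
$\bullet$ \emph{The case $l=l'\ne j$.} Since $\dot Z_j=\sum_{l\neq j}\|v_l\|_{L^2}^2\,k(Z_j-Z_l)$, we can absorb the last term of \eqref{deriv}. The symbol becomes
\[
\big(\tilde k(z_1-z_2)-k(Z_j-Z_l)\big)\cdot\nabla\psi_j^n(z_1)+r .
\]
The first term is supported in $|z_1-Z_j|\le L$. If $|z_2-Z_l|\le L$, the difference of the kernels and its derivatives are $O(D^{-3}(\rho_j(z_1)+\rho_l(z_2)))$, and the weight in \eqref{rem} is $O(D^{-4}\rho_j(z_1)^{n-3})$. Otherwise $\rho_l(z_2)=L$. So the symbol belongs to
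\[
S\Big(D^{-3}\big(\rho_j(z_1)^n+\rho_l(z_2)^n\big)+\rho_j(z_1)^n(\rho_l(z_2)/L)^N\Big).
\]
Its contribution is $O((D^{-3}+\delta_D)M_n)$. Note that $\delta_D\le C$.

\smallskip
$\bullet$ \emph{The case $l=l'=j$.} We translate $Z_j$ to $0$ and symmetrize in $(z_1,z_2)$. Apart from the remainders, the symbol is $b_0/2$, where
\[
b_0=\tilde k(z_1-z_2)\cdot\big(\nabla\psi^n(z_1)-\nabla\psi^n(z_2)\big).
\]
Let first $n=2$. Then $b_0\in S(1)$. Since $\tilde k(z)\cdot z=0$, it vanishes when $|z_1|,|z_2|\le L/2$. The third derivatives of $\psi^2$ are bounded and vanish for $|z|\le L/2$. Hence $b_0$ and $r$ belong to $S((\rho(z_1)/L)^N+(\rho(z_2)/L)^N)$, and contribute $O(\delta_D)$.

Let now $n=N$. We claim that $b_0$ and $r$ belong to
\[
S\big(\rho(z_1)^{N-4}\rho(z_2)^2+\rho(z_1)^2\rho(z_2)^{N-4}\big),
\]
which gives the contribution $O(M_{N-4}M_2)$. For $r$ this follows from \eqref{rem} and $\rho(z_1)\le C\la z_1-z_2\ra\rho(z_2)$. For $b_0$ we may assume $|z_2|\le|z_1|$. If $|z_2|\ge|z_1|/2$, the mean value theorem bounds $b_0$ and its derivatives by $C\rho(z_1)^{N-2}$, and $\rho(z_1)\asymp\rho(z_2)$. If $|z_2|<|z_1|/2$, write $\nabla\psi^N(z)=f(z)z$ with $f\in S(\rho^{N-2})$ real. Then
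\[
b_0=g(z_1-z_2)\,\big(f(z_1)-f(z_2)\big)\,(iz_1\cdot z_2).
\]
This and its derivatives are bounded by
\[
C\la z_1\ra^{-2}\la z_2\ra\rho(z_1)^{N-2}\le C\rho(z_1)^{N-4}\rho(z_2),
\]
because $\la z_2\ra/\la z_1\ra\le\rho(z_2)/\rho(z_1)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vortex}]
Initially $M_2+M_N\le C$. As long as $\delta_D\le D^{-6}$ and $t\le\tau_0D^3$, Lemma \ref{moments} gives $M_2\le C$. By H\"older's inequality it then gives
\[
\dot Y_N\le CD^{-3}Y_N+CY_N^{1-4/N}.
\]
Hence $Y_N^{4/N}\le CD^3$, and $\delta_D\le CD^{-N/4}=CD^{-7}$. For large $D$ the condition $\delta_D\le D^{-6}$ therefore holds up to time $\tau_0D^3$. The bound $M_2\le C$ is the conclusion.
\end{proof}

\section{A homoclinic loop for three vortices}

Consider three vortices with masses $(1,1,\mu)$. In this section $\mu$ varies near $[-\frac14,0]$, although we shall finally take $\mu>0$. Let $y=(y_1,y_2,y_3)$ be the positions relative to the centre of mass, let $\Ein$ be the Hamiltonian, and set
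\[
I=\sum\mu_j|y_j|^2,\qquad Q=\sum\mu_jy_j^2 .
\]
We use the coordinates
\[
d=\frac{y_2-y_1}2=|d|e^{i\theta},\qquad q=\frac1d\Big(y_3-\frac{y_1+y_2}2\Big)=re^{i\vartheta},
\]
in the region $r\le2$. With $\nu=\frac\mu{2+\mu}$, $p=(1+\nu r^2)^{1/2}$ and $U(q)=\frac1{|q-1|}+\frac1{|q+1|}$, we have
\[
I=2|d|^2p^2,\qquad Q=2d^2(1+\nu q^2),\qquad \Ein=\frac{1+2\mu U}{2|d|}.
\]
The first integral $G=\Ein\sqrt I$ depends only on $q$. It satisfies $G(q)-G(0)=\sqrt2\,\mu\,\Gamma(q)$, where
\[
\Gamma=p\,\big(U-2+A(r)\big),\qquad A(r)=\frac{(1+4\mu)r^2}{2(2+\mu)p(1+p)} .
\]
A direct computation from \eqref{PV} gives
\begin{equation}\label{red}
\begin{aligned}
\dot q&=-i(2+\mu)p^4(I/2)^{-3/2}\,\partial_{\bar q}\Gamma,\\
\dot d&=\frac d{|d|^3}\Big(\frac i4+\frac\mu2\big(k(1-q)+k(1+q)\big)\Big).
\end{aligned}
\end{equation}
These equations are analytic in $\mu$, also at $\mu=0$. The point $q=0$ is a collinear configuration in uniform rotation. Its angular velocity is $\Ein/I$, which for $I=2$ equals
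\[
\Omega=\tfrac14+\mu .
\]
We define
\[
\cM(y)=\dot Q-2i\,\frac{\Ein}I\,Q,
\]
where the derivative is taken along the three-vortex flow. Then $\cM(e^{i\alpha}y)=e^{2i\alpha}\cM(y)$, and $\cM=0$ when $q=0$.

\begin{lemm}\label{loop}
There exists $\mu>0$ such that $q=0$ is a nondegenerate saddle of $\Gamma$ with a homoclinic orbit, and such that a corresponding solution $y^0(t)$ with $I=2$ satisfies
\[
B:=\int_\R\cM(y^0(t))\,dt\ne0 .
\]
\end{lemm}

\begin{proof}
$\spadesuit$ We first construct the loop for all $\mu\in[-\frac14,0]$. For $r\le2$ we have $\frac37\le p^2\le1$ and $(2+\mu)p^2\ge2+5\mu\ge2(1+4\mu)$. Hence
\[
0\le A(r)\le\frac{r^2}8,\qquad A'(r)=\frac{(1+4\mu)r}{2(2+\mu)p^3}\le\frac1{2p}<1 .
\]
Near the origin $U-2=2(\re q)^2-(\im q)^2+O(r^4)$, so $0$ is a nondegenerate saddle.

On the imaginary axis, $2-U=2-2(1+r^2)^{-1/2}>r^2/8$ for $0<r\le2$, so $\Gamma<0$. On the real segment $(0,1)$ we have $U>2$, so $\Gamma>0$. On $(1,2]$ we have $U=2r/(r^2-1)$, with $U'\le-10/9$ and $U(2)+A(2)\le\frac43+\frac12<2$. So $\Gamma$ has exactly one zero $r_*$ in $(1,2)$, and it is simple. Finally, $\partial_\vartheta U<0$ for $0<\vartheta<\pi/2$.

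It follows that the zero set of $\Gamma$ in the right half disc is a simple loop through $0$ and $r_*$, contained in $r\le r_*$, on which $0$ is the only critical point. By \eqref{red} it is a homoclinic orbit. It persists for $\mu$ in an open interval containing $[-\frac14,0]$. We normalize $y^0$ by $I=2$, $q(0)=r_*$ and $\theta(0)=0$.

\smallskip
$\spadesuit$ The function $B(\mu)$ is real analytic on this interval. Indeed, by the stable manifold theorem with analytic parameters, $(\re q(t),\im q(t))$ extends holomorphically in $\mu$ near each point of the interval, with a bound $Ce^{-c|t|}$. Then $\theta(t)=\Omega t+O(1)$, and the integrand is $O(e^{(2|\im\mu|-c)|t|})$.

\smallskip
$\spadesuit$ It is therefore enough to prove that $B(-\frac14)\ne0$. For this mass $\Ein=0$ on the loop and $\Omega=0$. So $\theta$ has limits $\theta_\pm$ at $\pm\infty$, and
\[
B=\int_\R\dot Q\,dt=2\big(e^{2i\theta_+}-e^{2i\theta_-}\big).
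\]
Every solution of \eqref{PV} satisfies $\sum\mu_j\im(\bar y_j\dot y_j)=\Ein$. Here this reads $p^2\dot\theta+\nu r^2\dot\vartheta=0$, with $\nu=-\frac17$. By Stokes' formula,
\[
|\theta_+-\theta_-|=\Big|\oint\frac{r^2}{7-r^2}\,d\vartheta\Big|=\iint_{\text{interior of the loop}}\frac{14r}{(7-r^2)^2}\,dr\,d\vartheta .
\]
Since $A=0$, we have $r_*=(1+\sqrt5)/2$. The last integral is thus positive and at most $\pi r_*^2/(7-r_*^2)<\pi$. Hence $B(-\frac14)\ne0$.
\end{proof}

\section{Diffusion for five vortices}

We fix $\mu$ as in Lemma \ref{loop}, and take the masses $(1,1,\mu,m,\eta m)$. We shall choose $\eta$ small, then $m$ small, then $R$ large.

\subsection{The two scales}
Put the centre of mass at the origin and write
\[
z_j=R\zeta_0+y_j\quad(j\le3),\qquad \sum_{j\le3}\mu_jy_j=0,\qquad z_j=R\zeta_j\quad(j=4,5).
\]
Then $\zeta=(\zeta_0,\zeta_4,\zeta_5)$ is a configuration of three vortices with masses $(2+\mu,m,\eta m)$. Let $\Eout$ be its Hamiltonian and $\Iout$ its moment of inertia. In this section a prime denotes the derivative along the flow of $\Eout$. Set $X_j=\zeta_j-\zeta_0$, $r_j=|X_j|$, $\phi=\arg X_4-\arg X_5$, and
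\[
\sigma_0=\sum_{j=4,5}\frac{\mu_j}{r_j^3},\qquad
\sigma=\sum_{j=4,5}\frac{\mu_jX_j^2}{r_j^5},\qquad
S(\zeta)=(2+\mu)|\zeta_0|^{2s}+\sum_{j=4,5}\mu_j|\zeta_j|^{2s}.
\]
For bounded $y$ and $\zeta$,
\begin{equation}\label{moment}
R^{-2s}\sum_{j=1}^5\mu_j|z_j|^{2s}=S(\zeta)+o(1)\qquad(R\to\infty).
\end{equation}
We work in the compact set
\[
\cC=\Big\{\tfrac12\le r_4^2+\eta r_5^2\le2,\quad \tfrac32\le r_5/r_4\le2/\eta\Big\}.
\]
Its two ends are $\cC_-=\cC\cap\{r_5/r_4\le3\}$ and $\cC_+=\cC\cap\{r_5/r_4\ge1/(2\eta)\}$.

\begin{lemm}\label{outer}
If $\eta$, and then $m$, are small enough, the following holds.

(i) On $\cC$ we have $\sigma\ne0$ and $\phi'\ge c$. Moreover $\big||\sigma|'\big|\ge c$ wherever $|\sin2\phi|\ge\frac12$.

(ii) There is $\zeta^0\in\cC$ with $\Iout(\zeta^0)=m$ such that $S(\zeta^0)$ differs by a factor at least $2K$ from every value of $S$ on $\cC_-\cup\cC_+$.
\end{lemm}

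\begin{proof}
(i) For fixed $\eta$ we have $X_j'=(2+\mu)k(X_j)+O(m)$. Hence $r_j'=O(m)$ and $\phi'=(2+\mu)(r_4^{-3}-r_5^{-3})+O(m)$. The assertions follow from
\[
|\sigma|^2=m^2\big(r_4^{-6}+\eta^2r_5^{-6}+2\eta r_4^{-3}r_5^{-3}\cos2\phi\big).
\]

(ii) We have $|\zeta_0|\asymp m|X_4+\eta X_5|$ and $\Iout=m(r_4^2+\eta r_5^2+O(m))$. In the next estimates the constants do not depend on $\eta$ or $m$. On $\cC_-$ we have $r_4\asymp r_5\asymp1$, so $S\asymp m+m^{2s}$. On $\cC_+$ we have $r_4\asymp\eta^{1/2}$ and $r_5\asymp\eta^{-1/2}$, so
\[
c\,m\eta^{1-s}\le S\le C\big(m\eta^{1-s}+(m+m^{2s})\eta^s\big).
\]
As $\eta\to0$, the ratio of the values on $\cC_+$ to those on $\cC_-$ tends to $\infty$ if $s>1$, and to $0$ if $s<1$. We conclude by continuity along a path joining the two ends in $\cC\cap\{\Iout=m\}$.
\end{proof}

The symplectic form is the sum of the form in $y$ and of $R^2$ times the form in $\zeta$. On compact sets without collisions, Taylor's formula gives, together with all derivatives,
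\[
E=\Ein(y)+R^{-1}\Eout(\zeta)+R^{-3}P+O(R^{-4}),\qquad P=\tfrac14\sigma_0I+\tfrac34\re(\bar\sigma Q).
\]
The vector field is therefore an $O(R^{-3})$ perturbation of the one for $R=\infty$, in which $y$ follows the three-vortex flow and $\zeta$ is constant. We also have $\dot\zeta=R^{-3}\zeta'+O(R^{-5})$. We introduce
\[
W=\Eout+\tfrac12R^{-2}\sigma_0+\frac3{8\Omega}R^{-5}\im\big(\overline{\sigma'}Q\big).
\]

\begin{lemm}\label{slow}
On such compact sets,
\begin{equation}\label{Gdot}
\dot G=-\tfrac34R^{-3}\sqrt I\,\re(\bar\sigma\cM)+O(R^{-4}).
\end{equation}
If moreover $I=2+O(R^{-1})$ and $\Ein=2\Omega+O(R^{-1})$, then
\begin{equation}\label{Wdot}
\dot W=\frac3{8\Omega}R^{-5}\im\big(\overline{\sigma'}\cM\big)+O(R^{-6}).
\end{equation}
\end{lemm}

\begin{proof}
Let $Q_1=\cM+2i(\Ein/I)Q$ be the derivative of $Q$ along the three-vortex flow. The term $R^{-3}P$ adds $-\frac i2R^{-3}(\sigma_0y_j+3\sigma\bar y_j)$ to $\dot y_j$. Up to $O(R^{-4})$ we get
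\[
\dot I=3R^{-3}\re(i\bar\sigma Q),\qquad \frac{d\Ein}{dt}=-\tfrac34R^{-3}\re(\bar\sigma Q_1),
\]
the second formula by antisymmetry of the Poisson bracket. This gives \eqref{Gdot}. By the same antisymmetry,
\[
\frac{d\Eout}{dt}=-R^{-5}\Big(\tfrac14\sigma_0'I+\tfrac34\re\big(\overline{\sigma'}Q\big)\Big)+O(R^{-6}).
\]
The derivative of the second term of $W$ cancels the term in $\sigma_0'$. For the third term we use $\dot Q=\cM+2i\Omega Q+O(R^{-1})$, and we obtain \eqref{Wdot}.
\end{proof}

\subsection{One excursion}
For $R=\infty$, consider the manifold $\{q=0\}$ with $(I,\theta,\zeta)\in[1,3]\times\mathbb T\times\cC$. It is invariant and normally hyperbolic, and the differential of the flow on it grows at most linearly. We apply Fenichel's theorems on the persistence of such manifolds and of their stable and unstable foliations \cite{Fen1,Fen2}, after cutting off the perturbation outside the region under study. In the normal form version (see \cite{JT}) they give the following.

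There are $a_0,\lambda>0$ and, for large $R$, coordinates $(a,b,w)$ of class $C^3$, with $|a|,|b|<2a_0$ and $w=(I,\theta,\zeta)$, in which
\begin{equation}\label{NF}
\dot a=\lambda_+a,\qquad \dot b=-\lambda_-b,\qquad \dot w=\mathcal F(w)+O(|ab|).
\end{equation}
Here $\lambda_\pm\ge\lambda$ are bounded functions, and $\mathcal F$ has Lipschitz constant at most $\lambda/2$ after a fixed rescaling of $I$. These coordinates are $O(R^{-3})$-close in $C^1$ to those for $R=\infty$. In the latter, $(a,b)$ are Morse coordinates with $G-G(0)=\pm ab$, the variables $I$ and $\zeta$ are the original ones, and $\theta$ is shifted by a function of $(a,b)$. We choose the signs so that the loop leaves along $a>0$ and returns along $b>0$.

We identify $w$ with the point $(0,0,w)$ of $\Lambda=\{a=b=0\}$, and denote by $\Phi^t$ the flow on $\Lambda$. Since $\Lambda$ is $O(R^{-3})$-close to $\{q=0\}$ in $C^1$, it is a symplectic submanifold. Hence $\Phi^t$ preserves a volume form.

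Let $\cC_0=\{\zeta\in\cC:\ \Iout=m,\ 3\le r_5/r_4\le1/(2\eta)\}$, which lies in the interior of $\cC$. We shall only meet points $w$ such that
\begin{equation}\label{adm}
I=2+O(R^{-1}),\qquad \operatorname{dist}(\zeta,\cC_0)=O(R^{-1}).
\end{equation}
The orbit of $(a_0,0,w)$ follows the loop. After a bounded time $t_0$ it meets the section $\{b=a_0\}$ transversally, at a point $(a_+(w),a_0,w_+(w))$. The $\zeta$ components of $w$ and $w_+(w)$ differ by $O(R^{-3})$. When $a_+(w)=0$, the correspondence $w\mapsto w_+(w)$ is the scattering map of \cite{DLS}.

For $R=\infty$ and $I=2$, this orbit is a rotated and translated copy of $y^0$. Along it,
\[
\bar\sigma\int_\R\cM\,dt=|\sigma||B|e^{i\Theta(w)},\qquad \Theta(w)=2\theta-\arg\sigma(\zeta)+\text{const}.
\]
For large $R$, the phase $\Theta$ increases along $\Phi^t$ at the rate $2\Omega+o(1)$.

\begin{lemm}\label{excursion}
There are constants $c_1\ne0$ and $c_2>0$ such that the following holds as $R\to\infty$, uniformly for $w$ satisfying \eqref{adm}.

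(i) $\frac d{dt}W(\Phi^tw)=O(R^{-6})$ at $t=0$.

(ii) $a_+(w)=c_1R^{-3}\big(|\sigma|\cos\Theta(w)+o(1)\big)$.

(iii) If $a_+(w)=0$, then $W(w_+(w))-W(w)=c_2R^{-5}\big(|\sigma|'\sin\Theta(w)+o(1)\big)$.
\end{lemm}

\begin{proof}
On $\Lambda$ we have $q=O(R^{-3})$. Hence $\cM=O(R^{-3})$ and $G-G(0)=O(R^{-6})$ there. So (i) follows from \eqref{Wdot}.

Let $x(t)$ be the orbit of $(a_0,0,w)$ for $t\le t_0$. For $t>t_0$, let it be the orbit which is at $(0,a_0,w_+(w))$ at time $t_0$. Take $\ell=C\log R$ with $C$ large. By \eqref{NF}, the points $x(-\ell)$ and $x(\ell)$ are within $R^{-6}$ of $\Phi^{-\ell}w$ and $\Phi^{\ell-t_0}w_+(w)$ respectively.

On $[-\ell,\ell]$, the quantities $I$, $\Ein$ and $\zeta$ vary by $O(R^{-3}\ell)$, and $|\cM(x(t))|\le C(e^{-\lambda|t|}+R^{-3})$. On bounded time intervals, $x(t)$ is $o(1)$-close to the unperturbed homoclinic solution. Therefore
\begin{equation}\label{mel}
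\int_{-\ell}^\ell\cM(x(t))\,dt=|B|\frac\sigma{|\sigma|}e^{i\Theta(w)}+o(1).
\end{equation}
At time $t_0$ the function $G(x(t))$ jumps by $\mp(a_0+o(1))a_+(w)$, while $G(x(\ell))-G(x(-\ell))=O(R^{-6})$. Integrating \eqref{Gdot} and using \eqref{mel}, we get (ii).

If $a_+(w)=0$, there is no jump, and $\cos\Theta=o(1)$ by (ii). We integrate \eqref{Wdot} over $[-\ell,\ell]$, and use (i) to come back to $w$ and $w_+(w)$. The errors are $O(R^{-6}\ell)$. By \eqref{mel},
\[
W(w_+(w))-W(w)=\frac{3|B|}{8\Omega}R^{-5}\Big(\sin\Theta\,\frac{\re(\overline{\sigma'}\sigma)}{|\sigma|}+o(1)\Big),
\]
which is (iii).
\end{proof}

\subsection{Proof of Theorem \ref{diffusion}}
Let $\mathcal U$ be the open ball of radius $R^{-3}$ around the point $(2,0,\zeta^0)$ of $\Lambda$. Let $\cO$ be the union of the forward orbits of $\mathcal U$ under \eqref{PV}. It is an open set.

Suppose that, for some arbitrarily large $R$, the set $\cO$ contains a point of the coordinate domain with $\zeta$ within $R^{-1}$ of $\cC_-\cup\cC_+$. By \eqref{moment} and Lemma \ref{outer} (ii), the quantity $\sum\mu_j|z_j|^{2s}$ then changes by a factor at least $K$ along an orbit. If it decreases, we replace $z_j(t)$ by $\bar z_j(\tau_0-t)$, which also solves \eqref{PV}. The theorem follows in this case.

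We now assume that $R$ is large and that there is no such point, and we derive a contradiction. Define
\[
\cA=\{w:\ (0,b,w)\in\cO\ \text{ for some } |b|<2a_0\}.
\]
On $\cO$ the first integrals satisfy $E=2\Omega+O(R^{-1})$ and $R^2\Iout+I=R^2m+O(1)$. At a point $(0,b,w)$ we also have $G=G(0)+O(R^{-3})$. Together with our assumption, this shows that \eqref{adm} holds on $\overline\cA$. So $\cA$ is a nonempty, open, relatively compact subset of $\Lambda$. By \eqref{NF}, the variable $w$ follows $\Phi^t$ on $\{a=0\}$, so $\Phi^t\cA\subset\cA$ for all $t\ge0$. By Poincar\'e's theorem, recurrent points are dense in $\cA$.

The next lemma is a topological version of the shadowing lemma of \cite{GLS}.

\begin{lemm}\label{shadow}
Let $w\in\overline\cA$ and $0\le t_1<t_2$. If $a_+(\Phi^{t_1}w)\,a_+(\Phi^{t_2}w)<0$, there is $t\in[t_1,t_2]$ such that $a_+(\Phi^tw)=0$ and $w_+(\Phi^tw)\in\overline\cA$.
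\end{lemm}

\begin{proof}
By continuity and compactness we may assume that $w\in\cA$ is recurrent. Choose $b$ with $(0,b,w)\in\cO$. Then $(a,b,w)\in\cO$ for all small $a>0$. The orbit of this point reaches the section $\{a=a_0\}$ at a time $T(a)$, which is continuous in $a$ and tends to $\infty$ as $a\to0$. By \eqref{NF}, the product of the first two coordinates is $O(e^{-\lambda T(a)})$ during this passage. Gronwall's lemma shows that the exit point is within $CT(a)e^{-\lambda T(a)/2}$ of $(a_0,0,\Phi^{T(a)}w)$.

Take $T_n\to\infty$ with $\Phi^{T_n}w\to w$. There is an interval of small values of $a$ on which $T(a)-T_n$ stays in $[t_1,t_2]$, and equals $t_1$ and $t_2$ at the two endpoints. Follow the corresponding orbits along the loop, up to the section $\{b=a_0\}$. For large $n$, the first coordinates of the two extreme arrival points have opposite signs. So one of the arrival points has the form $(0,a_0,\tilde w_n)$. It belongs to $\cO$, hence $\tilde w_n\in\cA$. A subsequence gives the result as $n\to\infty$.
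\end{proof}

We now construct a sequence $w_n\in\overline\cA$, starting from any $w_0\in\cA$. Given $w_n$, let $\hat w=\Phi^{\sqrt R}w_n$, and let $\varsigma=\pm1$ be the sign of $|\sigma|'$ at $\hat w$ (either sign if it vanishes). During a bounded time interval $[t_1,t_2]$, the phase $\Theta(\Phi^t\hat w)$ runs through the arc of length $\pi/2$ centred at $\varsigma\pi/2$. By Lemma \ref{excursion} (ii), $a_+$ has opposite signs at the ends of this interval. Lemma \ref{shadow} provides $t\in[t_1,t_2]$ with $a_+(\Phi^t\hat w)=0$, and we set $w_{n+1}=w_+(\Phi^t\hat w)\in\overline\cA$.

At this time $\sin\Theta=\varsigma+o(1)$. By Lemma \ref{excursion} (i) and (iii),
\[
W(w_{n+1})-W(w_n)\ge c_2R^{-5}\Big(\big||\sigma|'(w_n)\big|-o(1)\Big),
\]
uniformly in $n$. By Lemma \ref{outer} (i), the angle $\phi$ increases at each step by an amount comparable with $R^{-5/2}$. So the steps with $|\sin2\phi|\ge\frac12$ have a positive lower density, independent of $R$. At these steps $\big||\sigma|'\big|\ge c$. For large $R$ it follows that $W(w_n)\to+\infty$. This is impossible, since $W$ is bounded on $\overline\cA$. The theorem is proved. \qed

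\section{Application to the nonlinear Schr\"odinger equation}

\subsection{Averaging}
Since $\overline{\cR(v)}=\cR(\bar v)$, complex conjugation exchanges the two signs of the resonant equation and preserves the norms. We therefore write the argument for $\kappa=1$.

\begin{lemm}\label{average}
Let $v_0$ belong to a fixed bounded set of $L^2$, and let $u$ solve \eqref{GP} with $u(0)=\eps v_0$. Let $v$ be the piecewise affine function defined by
\[
v(2n\eps^2)=\eps^{-1}e^{in\pi H}u(n\pi),\qquad n\ge0 .
\]
If $\eps$ is small, then $\|i\dot v-V_v^wv\|_{L^2}\le C\eps^2$ almost everywhere on $[0,\infty)$.
\end{lemm}

\begin{proof}
We use the Strichartz estimate $\|e^{-itH}f\|_{L^6([0,\pi]\times\R)}\le C\|f\|_{L^2}$ (see \cite{Car}), and the bound $\|u_1u_2u_3\|_{L^1_tL^2_x}\le C\prod\|u_j\|_{L^6_{t,x}}$ on time intervals of length $\pi$. By conservation of mass and Duhamel's formula, on each interval $[n\pi,(n+1)\pi]$,
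\[
\|u\|_{L^6_{t,x}}\le C\eps,\qquad \|u-e^{-i(t-n\pi)H}u(n\pi)\|_{L^6_{t,x}}\le C\eps^3 .
\]
Inserting this in Duhamel's formula gives, in $L^2$,
\[
v(2(n+1)\eps^2)=v(2n\eps^2)-i\pi\eps^2\,\cR\big(v(2n\eps^2)\big)+O(\eps^4).
\]
We conclude with Lemma \ref{hartree}, since $\cR$ is Lipschitz on bounded sets of $L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take the solution $(z_j)$ given by Theorem \ref{diffusion}, with a large factor $K'$ in place of $K$. Set
\[
v_0=\sum_{j=1}^5\sqrt{\mu_j}\,\varphi_{Dz_j(0)},\qquad S_0=\sum_{j=1}^5\mu_j|z_j(0)|^{2s}>0 .
\]
By \eqref{normB}, for large $D$ we have $\|v_0\|_s^2\asymp D^{2s}S_0$, with constants depending only on $s$.

Let $v$ satisfy the hypotheses of Theorem \ref{vortex}, and let $t\in[\tau_0D^3-1,\tau_0D^3]$. The discs of radius $D^{1/2}$ around the points $Z_j(t)$ are disjoint. By Theorem \ref{vortex}, the mass of $|\cB v(t)|^2$ in the $j$-th disc tends to $\mu_j$ as $D\to\infty$. Using \eqref{normB} again, we obtain for large $D$
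\begin{equation}\label{growth}
\|v(t)\|_s^2\ge c_sD^{2s}K'S_0\ge K^2\|v_0\|_s^2,
\end{equation}
provided that $K'$ was chosen large enough in terms of $K$ and $s$.

Now let $u(0)=\eps v_0$ with $\eps=\delta/\|v_0\|_s$, so that $\|u(0)\|_s=\delta$. By Lemma \ref{average}, the associated function $v$ satisfies the hypotheses of Theorem \ref{vortex} as soon as $\eps$ is small and $C\eps^2\le C_0D^{-6}$. For general $s$ we take $C_0=1$ and fix $D$ large, and the condition holds for all small $\delta$. If $s\ge3$ and $\delta$ is arbitrary, then $\eps\le C\delta D^{-3}$. The condition then holds for all large $D$, with a constant $C_0$ which depends on $\delta$ but not on $D$.

In both cases choose $n$ with $2n\eps^2\in[\tau_0D^3-1,\tau_0D^3]$. Since $e^{itH}$ is an isometry of $\cH^s$, \eqref{growth} gives $\|u(n\pi)\|_s\ge K\delta$. \qed

\section{Application to other traps}

The bound \eqref{growth} applies in particular to exact solutions of the resonant equation. This equation is invariant under $v\mapsto\alpha v(\alpha^2t)$ for $\alpha>0$. We thus have the following statement.

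\smallskip
(R) \emph{For $s>0$, $s\neq1$ and any $\delta,K>0$, the equation $i\dot v=\kappa\cR(v)$ has a Schwartz solution with $\|v(0)\|_s=\delta$ and $\|v(\tau)\|_s\ge K\delta$ for some $\tau>0$.}

\subsection{Proof of Theorem \ref{aniso}}
After rescaling the space variables and the amplitude, we may take $H_\omega=\sum\omega_j(-\partial_j^2+x_j^2)$. Fix $k>\max(s,d/2)$, so that $D(H_\omega^{k/2})$ is an algebra. The function $w=\eps^{-1}e^{itH_\omega}u$ solves
\[
i\dot w=\kappa\eps^2\mathcal N(t,w),\qquad \mathcal N(t,w)=e^{itH_\omega}\big(|e^{-itH_\omega}w|^2e^{-itH_\omega}w\big).
\]
In this algebra, $\mathcal N$ is almost periodic in $t$, and Lipschitz in $w$ on bounded sets, uniformly in $t$.

Let $g=h_0(x_2)\cdots h_0(x_d)$ and $w=f(x_1)g$. The frequencies of the component of $\mathcal N(t,w)$ on a Hermite mode $(n_1,\dots,n_d)$ have the form $2\omega_1l+2\sum_{j\ge2}\omega_jn_j$ with $l\in\mathbb Z$. By hypothesis such a frequency vanishes only if $l=0$ and $n_2=\dots=n_d=0$. So the mean of $\mathcal N(\cdot,fg)$ is $c\,\cR(f)g$, with $c=\int g^4$.

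Take $v$ as in (R), and set $\tilde w(t)=v(c\eps^2t)g$. The trajectory of $v$ on $[0,\tau]$ is compact. Hence
\[
\eps^2\int_0^t\big(\mathcal N(t',\tilde w(t'))-c\,\cR(v(c\eps^2t'))g\big)\,dt'\longrightarrow0\qquad(\eps\to0),
\]
uniformly for $c\eps^2t\le\tau$. By Gronwall's lemma, the solution with $w(0)=\tilde w(0)$ exists on this interval, and $w-\tilde w\to0$ uniformly in $D(H_\omega^{k/2})$. The theorem follows, since $\|H_\omega^{s/2}(fg)\|_{L^2}\asymp\|f\|_s$. \qed

\subsection{Proof of Theorem \ref{partial}}
We use the existence of modified wave operators \cite{HT} in the following special case. For every large integer $N$ there is $\eps_N>0$ with the following property. Let $g_0(\xi,y)$ be supported in $|\xi|\le1$, with $\|g_0\|_{H^2(\R_\xi;\cH^N)}\le\eps_N$. For each $\xi$, let $g(\tau,\xi,\cdot)$ solve $i\partial_\tau g=\kappa\cR(g)$ with datum $g_0(\xi,\cdot)$. Then \eqref{GP2} has a solution $U\in C([0,\infty);X^N)$ such that
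\[
\big\|e^{it(-\Delta+y^2)}U(t)-\mathcal F_x^{-1}g(c\log t)\big\|_{X^N}\longrightarrow0\qquad(t\to+\infty).
\]
Here $\mathcal F_x$ is the Fourier transform in $x$, and $c>0$ is a numerical constant.

Choose $\chi_n\in C_c^\infty(-1,1)$, $n\ge1$, with disjoint supports and with $\chi_n=1$ on an interval $J_n$. By (R) there are solutions $v_n$ of the resonant equation and times $\tau_n>0$ such that
\[
\|\chi_n\|_{H^2}\|v_n(0)\|_N\le2^{-n}\eps_N,\qquad |J_n|^{1/2}\|v_n(\tau_n)\|_N\ge n .
\]
Take $g_0=\sum_n\chi_n(\xi)v_n(0,y)$. Then $g(\tau,\xi,\cdot)=v_n(\tau)$ for $\xi\in J_n$, so $\|g(\tau_n)\|_{L^2_\xi\cH^N}\ge n$. This norm is bounded on bounded time intervals, hence $\tau_n\to\infty$. Therefore $\|U(t)\|_{X^N}\to\infty$ along the times $t=e^{\tau_n/c}$. \qed

\end{document}
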